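\documentclass[11pt]{amsart}
\usepackage{amssymb}
\swapnumbers

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\EE{{\mathbf E}}
\def\CC{{\mathcal C}}
\def\NN{{\mathcal N}}
\def\eps{\varepsilon}
\def\len{\operatorname{length}}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\title[Non-flat tori with Euclidean stable norm]{Eikonal equations on thickened networks and non-flat tori with Euclidean stable norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every flat torus of dimension at least ten has the same stable norm as some non-flat $C^\infty$ Riemannian torus. Thus the critical values of the Eikonal equation do not detect flatness, and Mather's functions can be exactly quadratic for a non-integrable system. More generally, on any closed manifold of dimension at least ten, every Euclidean norm on the first homology is a stable norm. In dimension at least $78$ the conformal class can be prescribed. The metrics are built around an embedded network whose arc lengths are modulated by a smooth recurrent motion, and the stable norm is computed by means of a discrete functional inequality.
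\end{abstract}

\maketitle

\section{Introduction}

The large scale behaviour of fronts in a periodic medium is governed by the critical values of the Eikonal equations
\[ |c+du|_g=a \qquad\hbox{on } \T^n, \]
where $c$ ranges over the cohomology classes. As a function of $c$, the critical value is the effective Hamiltonian of homogenization theory, and it is dual to the {\it stable norm} of $g$. A basic inverse problem is to decide what this function reveals about the medium. Its first instance is the following question.

\smallskip
\centerline{\it If the stable norm of a Riemannian torus is Euclidean, is the torus flat?}
\smallskip

Here a norm is called Euclidean if it comes from a scalar product. Bangert \cite{Bangert94} gave an affirmative answer for $n=2$. To our knowledge the question has remained open in every dimension $n\ge3$.

In this article we show that the answer is negative, for $C^\infty$ metrics, in every dimension $n\geq 10$. Every Euclidean norm occurs, and the torus may be replaced by any closed manifold. For $n\ge78$ the metric can be taken conformally flat. Hence there is a smooth, periodic, non-constant speed of propagation whose effective fronts are exactly round. In these examples the Eikonal equation has no $C^1$ solution for any $c\neq0$, although Mather's $\alpha$ and $\beta$ functions are quadratic forms. So no amount of regularity of these functions implies integrability. The precise statements are collected in Section \ref{summary}.

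Our starting point is the Eikonal equation on a finite network. Siconolfi and Sorrentino \cite{SS} reduced it to a discrete equation whose critical value is determined by finitely many cycles. The stable unit ball of a network is therefore a polytope. We round off this polytope by letting the lengths of the arcs depend on an equidistributed sequence. The crucial point is that one sequence serves for all homology directions at once. The dimension needed to generate it is thus independent of the first Betti number.

Most of the work goes into generating the sequence by a smooth system which minimizing curves cannot profitably disturb. The construction uses cutoff functions and is not perturbative. It leaves open the dimensions $3\le n\le 9$ and the real-analytic case.

\subsection{Previous related literature}
The link between differentiability of the minimal average action and invariant foliations was found, in two degrees of freedom, by Mather \cite{Mather90} and Bangert \cite{Bangert94}. Massart and Sorrentino \cite{MS} extended it to Tonelli Lagrangians on surfaces. For the problems it raises in higher dimension see \cite{BangertICM,BIK,MS}. Burago and Ivanov proved that a torus without conjugate points is flat \cite{BI94}, and that so is a torus having the stable norm {\it and the volume} of a flat one \cite{BI95}. Local rigidity near flat metrics, and non-rigidity of the codimension one stable norm on $\T^3$, are treated in \cite{MNS}.

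Confining minimizers near a system of closed curves is an idea of Hedlund \cite{Hedlund}. It realizes symmetric polytopes with vertices in rational directions as stable unit balls in dimension at least three \cite{BB,JTY}. For homogenization on networks see \cite{PSS}.

We borrow several other ideas. Averaging a threshold to remove the effect of quantization is known as dithering \cite{Schuchman}, and our discrepancy estimate follows Halton \cite{Halton}. Fractal sets in the spirit of Whitney \cite{Whitney} were used to make small displacements expensive, in finite smoothness, in \cite{BIK,Mather04}. Superposing ever slower motions is typical of the method of Anosov and Katok \cite{AK}. The coding of computations by Cantor sets, the nesting of subroutines and the undoing of a computation come from Moore \cite{Moore}, Hooper \cite{Hooper} and Bennett \cite{Bennett}, respectively.

\section{Preliminaries on Stable Norms}\label{prelim}

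Let $M$ be a closed connected manifold and let $\Gamma\subset H_1(M;\R)$ be the lattice of integral classes. Given a Riemannian metric $g$ and $h\in\Gamma$, let $\ell_g(h)$ be the least length of a closed curve in the class $h$. The limit $\|h\|_g=\lim_k \ell_g(kh)/k$ extends to a norm on $H_1(M;\R)$, the {\it stable norm}; see \cite[Chapter 4]{GromovMS}.

Fix a closed $1$-form $\omega_M$ with values in $H_1(M;\R)$ whose integral over each closed curve is the class of that curve. For an arbitrary curve put $[\gamma]=\int_\gamma\omega_M$. Closing $\gamma$ by an arc of bounded length gives
\begin{equation}\label{closing}
\|[\gamma]\|_g\le \len_g(\gamma)+C.
\end{equation}

For a closed $1$-form $c$, the equation
\begin{equation}\label{eik}
|c+du|_g=a \qquad \hbox{on } M
\end{equation}
has a viscosity solution for exactly one $a$, namely the dual norm $\|c\|_g^*$ of the class of $c$. Mather's functions of the Lagrangian $\frac12|v|_g^2$ are $\alpha(c)=\frac12(\|c\|^*_g)^2$ and $\beta(h)=\frac12\|h\|_g^2$. See \cite{LPV,CIPP,MS}. These facts serve only to interpret our results.

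\begin{Lemma}\label{squares}
Let $|\cdot|$ be a Euclidean norm on $H_1(M;\R)$, with dual norm $|\cdot|_*$. There are $h_1,\dots,h_p\in2\Gamma$ and $\lambda_1,\dots,\lambda_p>0$ such that
\[|c|_*^2=\sum_{\nu=1}^p\lambda_\nu\langle c,h_\nu\rangle^2 \qquad\hbox{for all } c\in H^1(M;\R).\]
\end{Lemma}
\begin{proof}
The convex cone generated by the forms $\langle\cdot,h\rangle^2$, $h\in2\Gamma$, is dense in the cone of nonnegative quadratic forms. Being convex, it contains the interior of that cone.
\end{proof}

\section{Setting}\label{setting}

We consider a graph with one vertex and a finite set $\EE$ of oriented loops, also called {\it symbols}. An integer $p\ge1$ is fixed, and $\nu$ always ranges over $\{1,\dots,p\}$.

\begin{Definition}
A {\it switched system} assigns to each $e\in\EE$ an orientation preserving $C^\infty$ diffeomorphism $F_e$ of $\R^7$, numbers $s^\nu(e)\in\{0,1\}$, and $C^\infty$ functions $W^\nu_e$ (the {\it charges}) and $V_e\ge0$ (the {\it penalty}) on $\R^7$.
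\end{Definition}

Put $\CC=[-2,2]^7$. A {\it chain} is a sequence $(e_k,x_k)_{0\le k<N}$ in $\EE\times\CC$, with $N\geq 1$. Its {\it errors} and its {\it defect} are
\[\eps_k=|x_{k+1}-F_{e_k}(x_k)|,\qquad E=\sum_{k<N-1}\eps_k^2+\sum_{k<N}V_{e_k}(x_k).\]
An {\it exact orbit} is an infinite sequence $(e_k,x_k)_{k\geq0}$ in $\EE\times[-1,1]^7$ whose errors and penalties all vanish. We write $s_k^\nu=s^\nu(e_k)$ and $W^\nu_k=W^\nu_{e_k}(x_k)$.

\begin{Definition}
A switched system is {\it quadratic} if the following hold.
\begin{itemize}
\item[{\bf (Q1)}] For each $\tau\in[0,1]^p$ there is an exact orbit along which, for all $\nu$, the averages of $s^\nu_k$ and $W^\nu_k$ converge to $\tau_\nu$ and $\tau_\nu^2/2$.
\item[{\bf (Q2)}] There is $C$ such that for all chains, all $\nu$ and all $\tau\in[0,1]$
\[\sum_{k<N}\Big(\tau s^\nu_k-W_k^\nu-\frac{\tau^2}2\Big)\le C\,(1+E).\]
\end{itemize}
\end{Definition}

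\section{Strategy of the proof}

Suppose that at time $k$ one may buy $s_k\in\{0,1\}$ units, each worth $\tau$, at the price $\theta_k$. If $\theta_k$ is equidistributed in $[0,1]$, the best average profit is
\[\int_0^1(\tau-\theta)_+\,d\theta=\frac{\tau^2}2 .\]
In the geometric problem, buying a unit means making one more turn in the homology direction $h_\nu$, and the price is extra length. Lemma \ref{squares} then produces the required norm.

A curve can deviate from the prescribed motion by $\eps$ at a cost of order $\eps^2$. It must not be able to lower its total price by more than that. This is the content of (Q2), and it prevents us from using the price itself as a coordinate. We expand the price in digits instead, and store the digits in a Cantor set in $\R^5$ with comparatively wide gaps. From time to time each digit is amplified and read, and its share of the price is charged for a whole period of purchases.

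\begin{itemize}
\item[-] In Section \ref{local} we construct a switched system and prove (Q1).
\item[-] In Section \ref{global} we prove (Q2), and deduce the existence of discrete subsolutions.
\item[-] In Section \ref{back} we turn the system into a metric on a thickened network of dimension $7+2+1$, which we embed in $M$.
\end{itemize}

\section{Local part: the maps on the edges}\label{local}

\subsection{Digits and scales}
Let $b_1<b_2<\cdots$ be the primes larger than $31$ and let $P_i=b_1\cdots b_i$, $P_0=1$. Digits $d_i\in\{0,\dots,b_i-1\}$ determine the number
\begin{equation}\label{theta}
\theta=\sum_{i\ge1}\frac{d_i}{P_i}=\frac12+\sum_{i\ge1}\frac1{P_i}\Big(d_i-\frac{b_i-1}2\Big)\in[0,1].
\end{equation}
Put $I_0=0$ and $I_j=5\cdot2^{j^2}$ for $j\geq1$. The {\it level} $j(i)$ of the $i$-th digit is the $j$ with $I_{j-1}<i\le I_j$. Its {\it slot} $a(i)\in\{1,\dots,5\}$ is the residue of $i$ modulo $5$. Set $\mu_i=1$ for $i\le0$ and
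\[\mu_i=\frac{\mu_{i-5}}{2^{j(i)+10}\,b_i}\qquad (i\ge1).\]
If $l<i$ have the same slot, then $\mu_l\in b_i\mu_i\Z$. Moreover
\begin{equation}\label{tail}
\sum_{l>i,\ a(l)=a(i)}b_l\mu_l\le 2^{-j(i)-9}\mu_i .
\end{equation}

Let $m_*$ be a large integer, depending on $p$. Put $\delta_m=2^{-(m+m_*)!}$, $m_j=j(2p+2)$ and $T_0=2$. For $j\ge1$ and $1\le a\le5$ put
\begin{gather*}
K_j=\delta_{m_{j-1}+2}^{-1/2},\qquad T_j=31K_jT_{j-1},\qquad \rho_j=\delta_{m_j},\\
\kappa_j=\rho_j^{\,m_j},\qquad Z_{j,a}=\frac{100}{\kappa_j\,\mu_{I_j-5+a}},\qquad Z_j=\max_aZ_{j,a}.
\end{gather*}
Each $K_j$ is a power of $2$, so $T_j$ is prime to every $b_i$.

\begin{Lemma}\label{sizes}
For $m_*$ large enough the following hold.
\begin{itemize}
\item[i)] $\sum_{l>m}\delta_l^{1/2}\le\delta_m^2\le\delta_m/100$.
\item[ii)] $T_j\le K_j^2$. Each of the numbers $2p(1+\log_2T_j)+I_j$, $\ 1+\sum_{i\le I_j}b_i$ and $\log Z_j$ is at most $K_j^{1/2}$.
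\item[iii)] As $i\to\infty$, with $j=j(i)$, the numbers $i$, $b_i$, $T_j$, $\kappa_j^{-1}$ are $P_i^{o(1)}$, and
\[\mu_i^{-1}=P_i^{1/5+o(1)},\qquad Z_1\cdots Z_{j-1}\le P_i^{1/5+o(1)}.\]
\end{itemize}
\end{Lemma}

Now let the digits depend on time, and let $\theta_k$ be given by \eqref{theta} with $d_i=d_i(k)$. We say that $d_i$ is {\it steady} on an interval of integers if, for some integer $k_i$,
\[d_i(k)\equiv\big\lfloor (k+k_i)/T_{j(i)}\big\rfloor \pmod{b_i}\]
on that interval. This is automatic on a singleton.

\begin{Lemma}\label{arith}\hfill
\begin{itemize}
\item[i)] If all the $d_i$ are steady on $[0,\infty)$, then $\theta_k$ is equidistributed in $[0,1]$.
\item[ii)] Suppose that, for each $i$, the interval $[0,N)$ splits into $n_i$ intervals on each of which $d_1,\dots,d_i$ are steady. Then, for $\tau\in[0,1]$,
\[\Big|\sum_{k<N}(\tau-\theta_k)_+-\frac{N\tau^2}2\Big|\le\sum_{i\geq1} n_i\,\frac{2\,i\,b_i^3\,T_{j(i)}}{P_i}.\]
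\end{itemize}
\end{Lemma}

Both lemmas are proved in Appendix \ref{proofs}.

\subsection{The program}
We first describe the system as a program. It acts on real variables $w\in\R^5$ and $z\in\R$, and on integer {\it registers} $R_0,R_1,\dots$. The register $R_0=\varphi_0\in\{0,1\}$ has level $0$. It is followed by the registers of levels $1,2,\dots$. Those of level $j$ are, in this order,
\[\sigma_j\in[0,30],\qquad r_j\in[0,K_j-1],\qquad Q_j^1,\dots,Q_j^p,\ A_j^1,\dots,A_j^p\in[0,T_j].\]
Thus $r_j$ has index $m_{j-1}+2$, and $A_j^p$ has index $m_j$. We call $\sigma_j$ the {\it stage} and $\varphi_j=K_j\sigma_j+r_j$ the {\it phase} of level $j$. Level $j\ge1$ {\it ticks} when
\[\varphi_0=\dots=\varphi_{j-2}=1,\qquad\varphi_{j-1}=0.\]
At most one level ticks at a time. The symbols are
\[e=(s,\eta_0,\eta,\zeta)\in\EE:=\{0,1\}^p\times\{-1,1\}\times\{0,1,2\}\times\{0,1\}.\]

In a step with symbol $e$, we add $\eta_0$ to $\varphi_0$ and $s^\nu$ to every $A^\nu_j$. If level $j$ ticks, we add to $(\sigma_j,r_j)$ the vector $(0,1)$, $(1,1-K_j)$ or $(-30,1-K_j)$, according as $\eta=0,1$ or $2$. We also execute instruction number $r_j$ of stage $\sigma_j$ in the list below. All tests and right-hand sides use the values before the step. Lemma \ref{sizes} ii) shows that the $K_j$ instructions of a stage suffice, and unused ones do nothing.

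\smallskip
\noindent{\it Stage $0$.} For each $\nu$ there are the instructions $Q_j^\nu\leftarrow Q_j^\nu-\zeta2^l$, $0\le l\le\log_2T_j$, followed by the instructions $Q_j^\nu\leftarrow Q_j^\nu+\zeta2^l$ for the same $l$. Then, for each digit $i$ of level $j$, there is one {\it write}
\[w_{a(i)}\leftarrow w_{a(i)}+\mu_i(1-\zeta b_i).\]

\noindent{\it Stages $1$ to $30$.} These form ten {\it rounds} $(1,+),(1,-),\dots,(5,+),(5,-)$. The round $(a,\pm)$ consists of three stages.
\begin{itemize}
\item[-] {\it Contraction.} Each of the $K_j$ instructions is $z\leftarrow Z_{j,a}^{-1/K_j}z$.
\item[-] {\it Reading.} The first instruction is the {\it load} $z\leftarrow z\pm\kappa_jw_a$. Then, for each $i\le I_j$ with slot $a$, there are $b_i-1$ instructions $z\leftarrow z\mp\zeta\kappa_j\mu_i$. The number $v_i$ of those executed with $\zeta=1$ is the {\it declared value} of digit $i$.
\item[-] {\it Expansion.} Each of the $K_j$ instructions is $z\leftarrow Z_{j,a}^{1/K_j}z$.
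\end{itemize}
If nothing else acts on $z$, the round changes $z$ by
\begin{equation}\label{round}
\pm\frac{100}{\mu_{I_j-5+a}}\Big(w_a-\sum_{i\le I_j,\ a(i)=a}\mu_iv_i\Big),
\end{equation}
where $w_a$ is taken at the load. The tick with $\varphi_j=31K_j-1$ is called {\it closing}. At a closing tick we also subtract $Q_j^\nu$ from $A_j^\nu$, for each $\nu$.

The charge of a step is $W^\nu=\frac12s^\nu+\sum_iW^{\nu,i}$. Here, with $j=j(i)$,
\[W^{\nu,i}=Q_j^\nu\,(\zeta-\tfrac12)/P_i\]
at the $b_i-1$ ticks at which level $j$ declares digit $i$ in the round $(a(i),+)$. Otherwise $W^{\nu,i}=0$.

A step is {\it legal up to level $j$} if the registers of levels $\le j$ stay in their ranges, and if any closing tick of a level $l\le j$ leaves all the $A_l^\nu$ equal to $0$. The ranges force the choices of $\eta_0$ and $\eta$: in legal steps $\varphi_0$ alternates, and each tick of a level $l\le j$ adds $1$ to $\varphi_l$ modulo $31K_l$. By induction on $j$, the string $(\varphi_0,\dots,\varphi_j)$ then runs cyclically through all its $T_j$ values. We record two consequences.
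\begin{itemize}
\item[{\bf (a)}] A level higher than $j$ can tick only if $\varphi_0=\dots=\varphi_{j-1}=1$ and $\varphi_j\in\{0,1\}$. This happens twice in $T_j$ steps, and levels $1,\dots,j$ are then in stage $0$.
\item[{\bf (b)}] Call {\it $j$-cycle} the $T_j$ steps following a closing tick of level $j$. Since $A_j^\nu$ vanishes at both ends of a cycle, the value of $Q^\nu_j$ in stages $1$ to $30$ is the sum of $s^\nu$ over the cycle. Hence, if digit $i$ of level $j$ is declared as $v_i$ in the round $(a(i),+)$,
\begin{equation}\label{bill}
\sum_{\rm cycle}W^{\nu,i}=\frac1{P_i}\Big(v_i-\frac{b_i-1}2\Big)\sum_{\rm cycle}s^\nu .
\end{equation}
\end{itemize}

\subsection{Smooth realization}
We encode the registers by $y=\sum_m\delta_mR_m$. Both $R_m$ and its increment are at most $\delta_m^{-1/2}$ in absolute value. The increment depends only on $e$ and $R_0,\dots,R_{m-1}$.

For a string $\mathbf R=(R_0,\dots,R_m)$ within the ranges, put $y(\mathbf R)=\sum_{l\le m}\delta_lR_l$. By Lemma \ref{sizes} i), these points are at mutual distance at least $\delta_m$. The {\it cell} of $\mathbf R$ is the closed interval of radius $\delta_m/10$ about $y(\mathbf R)$. Fix a smooth $\chi:\R\to[0,1]$ equal to $1$ on $[-\frac1{10},\frac1{10}]$ and supported in $(-\frac15,\frac15)$. A function $f$ of $(R_0,\dots,R_m)$ has the interpolation
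\[\widehat f(y)=\sum_{\mathbf R}f(\mathbf R)\,\chi\Big(\frac{y-y(\mathbf R)}{\delta_m}\Big),\qquad \|\widehat f\|_{C^r}\le C_r\,\delta_m^{-r}\max|f|.\]
It equals $f(\mathbf R)$ on the cell of $\mathbf R$, and $|\widehat f|\le\max|f|$. The bump attached to a string is supported in the cell of each of its proper initial segments.

For fixed $e$, a step of the program has the form
\begin{equation}\label{Fe}
(y,w,z)\longmapsto\big(y+f_1,\ w+f_2,\ \exp(f_3)\,z+f_4\cdot w+f_5\big).
\end{equation}
Here $f_1$ is a sum over the registers, and we interpolate its $m$-th term as a function of $R_0,\dots,R_{m-1}$. The quantities $f_2,\dots,f_5$ and $W^\nu-\frac12s^\nu$ are sums over the levels. We interpolate the $j$-th term of $f_3$ as a function of the registers up to $\sigma_j$; this is possible because it does not depend on $r_j$. The other $j$-th terms are interpolated as functions of $R_0,\dots,R_{m_j}$. This defines $F_e$ and $W_e^\nu$ at every $x=(y,w,z)\in\R^7$. Finally, put
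\[V_e(x)=\sum_{j\ge1}\kappa_j\Big(1-\sum_{\mathbf R}\chi\Big(\frac{2(y-y(\mathbf R))}{\rho_j}\Big)\Big),\]
where $\mathbf R$ ranges over the strings $(R_0,\dots,R_{m_j})$ from which $e$ is legal up to level $j$.

\begin{Proposition}\label{smooth}
These data form a switched system.
\end{Proposition}
\begin{proof}
Fix $r$. For $m\geq1$, the $m$-th term of $f_1$ has $C^r$ norm at most $C_r\delta_m^{1/2}\delta_{m-1}^{-r}$. By Lemma \ref{sizes} ii), the $j$-th term of $f_3$ is bounded by $K_j^{-1/2}$. Its $C^r$ norm is thus at most $C_r\delta_m^{1/4}\delta_{m-1}^{-r}$, with $m=m_{j-1}+2$. By Lemma \ref{sizes} iii), all the other $j$-th terms, including those of $V_e$, are bounded by $\kappa_j$ for large $j$. Their $C^r$ norms are then at most $C_r\rho_j^{m_j-r}$. All these series converge.

Moreover $|f_1'|\le C\sum_m\delta_m<\frac12$ for $m_*$ large. The triangular map \eqref{Fe} is therefore an orientation preserving diffeomorphism.
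\end{proof}

\begin{Proposition}\label{Q1}
The system satisfies {\rm (Q1)}.
\end{Proposition}
\begin{proof}
Start with all registers, $w$ and $z$ equal to $0$, and advance the phases legally. Count the steps up to the first closing tick of level $j$ as the first $j$-cycle. Let $d_i(k)$ be the ordinal number, modulo $b_i$, of the $j(i)$-cycle containing $k$. Each $d_i$ is steady. Put $s^\nu_k=1$ if $\theta_k<\tau_\nu$, and $s^\nu_k=0$ otherwise.

We choose $\zeta$ as follows. In stage $0$ of each $j$-cycle we empty $Q_j^\nu$, and refill it with the sum of $s^\nu$ over that cycle. We keep $w_a=\sum_{a(i)=a}\mu_i\tilde d_i$ with stored digits $0\le\tilde d_i<b_i$, by using $\zeta=1$ in a write exactly when $\tilde d_i=b_i-1$. In each round we declare the digits stored at the load. All steps are then legal up to every level. The point $y$ is within $\delta_m/100$ of the centre of a cell for every $m$. So the maps $F_e$ execute the program and the penalties vanish. Clearly $y$ and the $w_a$ lie in $[0,1]$.

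To bound $z$, let $z_j$ be the value it would have if only the instructions of level $j$ acted on it. Let $\pi_j\in(0,1]$ be the product of the multipliers applied so far by level $j$. The bracket in \eqref{round} consists of the stored digits of levels higher than $j$. By (a), these do not change during stages $1$ to $30$. Hence the rounds $(a,+)$ and $(a,-)$ cancel, and $(z_j,\pi_j)=(0,1)$ whenever $\sigma_j=0$. By \eqref{tail}, at all times $|z_j|\le100\cdot2^{-j-9}+\kappa_j$. A level ticks only when the lower ones are in stage $0$, so induction on time gives
\[z=z_1+\pi_1z_2+\pi_1\pi_2z_3+\cdots.\]
Thus $|z|\le1$, and we have an exact orbit.

Formula \eqref{bill} holds on each completed cycle, with $v_i=d_i(k)$. An unfinished cycle contributes an error of at most $T_{j(i)}b_i/P_i$, which is summable in $i$. By \eqref{theta},
\[\sum_{k<N}W_k^\nu=\sum_{k<N}s_k^\nu\theta_k+O(1).\]
Lemma \ref{arith} i) now gives the averages $\tau_\nu$ and $\tau_\nu^2/2$.
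\end{proof}

\section{Global part: the discrete functional inequality}\label{global}

\subsection{Reading the digits along a chain}
We first show that the lower levels restore $z$ whatever symbols are used, provided $z$ stays bounded.

\begin{Lemma}\label{undo}
Consider consecutive steps which are legal up to level $l$. Let $(w,z)$ evolve by the instructions of levels $\le l$ only, with $|z|\le3$ throughout. If levels $1,\dots,l$ are in stage $0$ at the beginning and at the end, then the initial and final values of $z$ agree.
\end{Lemma}
\begin{proof}
We use induction on $l$, the case $l=0$ being trivial. By (a) and the induction hypothesis, the stretches before, between and after the ticks of level $l$ leave $z$ unchanged. Level $l$ performs complete pairs of rounds $(a,+),(a,-)$. Between the two loads of a pair, $w_a$ changes only through writes of lower levels, hence by a multiple of $\mu_{I_l-5+a}$. By \eqref{round}, the pair changes $z$ by an element of $100\Z$. This change is at most $6$ in absolute value, so it is zero.
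\end{proof}

Fix a chain, with $x_k=(y_k,w_k,z_k)$ and defect $E$. A step $k<N-1$ is {\it $j$-good} if $\eps_k^2$, $V_{e_k}(x_k)$ and $V_{e_{k+1}}(x_{k+1})$ are all less than $\kappa_j$. In that case $y_k$ and $y_{k+1}$ lie in cells of strings $\mathbf R$ and $\mathbf R'$ of registers of levels $\leq j$, and $e_k$ is legal from $\mathbf R$. Let $\mathbf R^+$ be the successor of $\mathbf R$ in the program. Since $\eps_k\le\rho_j/10$, Lemma \ref{sizes} i) gives
\[|y(\mathbf R')-y(\mathbf R^+)|\le\big(\tfrac3{10}+\tfrac1{100}\big)\rho_j.\]
So $\mathbf R'=\mathbf R^+$. Along $j$-good steps the registers of levels $\le j$ therefore follow the program legally. The interpolated terms of higher levels act on $(w,z)$ only at the steps described in (a).

A {\it regular $j$-cycle} is a $j$-cycle whose steps, and the closing tick preceding them, are $j$-good. Regular $j$-cycles are pairwise disjoint. Every step at distance more than $T_j+1$ from the ends of the chain and from the steps that are not $j$-good belongs to one of them. H\"older's inequality is not needed to count the remaining steps: at most $3E/\kappa_j$ steps $k<N-1$ fail to be $j$-good, so
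\begin{equation}\label{irregular}
\#\{k \hbox{ in no regular $j$-cycle}\}\le C\,T_j\kappa_j^{-1}(1+E).
\end{equation}
If $k$ lies in a regular $j(i)$-cycle, let $d_i(k)$ be the value declared for digit $i$ by level $j(i)$ in the round $(a(i),+)$ of that cycle. Otherwise put $d_i(k)=0$.

\begin{Lemma}\label{increment}
Let $j=j(i)$ and $\Theta_i=200\,(\kappa_j\mu_i)^{-1}Z_1\cdots Z_{j-1}$. Suppose that the sum $\eps$ of the errors over two adjacent regular $j$-cycles is at most $(2T_j\Theta_i)^{-1}$. Then $d_i$ increases by $1$ modulo $b_i$ from the first cycle to the second.
\end{Lemma}
\begin{proof}
Put $a=a(i)$, and note that $\eps\le\mu_i/100$. In either cycle consider the following time interval. It starts at the first tick of the round $(a,+)$ of level $j$. It stops during the expansion stage of that round, as soon as the product $G$ of the expansion factors of level $j$ reaches $100/(\kappa_j\mu_i)$. This does happen, because $Z_{j,a}\ge100/(\kappa_j\mu_i)$. Each factor is at most $2$, so
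\[\frac{100}{\kappa_j\mu_i}\le G\le\min\Big\{\frac{200}{\kappa_j\mu_i},\,Z_{j,a}\Big\}.\]
By (a), no level higher than $j$ acts on $(w,z)$ in this interval. Let $(\widehat w,\widehat z)$ start from the same value as $(w,z)$ and follow the same instructions, without errors.

On any subinterval, the multipliers of a level $l<j$ have product at most $Z_l$, and those of level $j$ have product at most $G$. The total product is thus at most $\Theta_i$. Consequently
\[|w-\widehat w|\le\eps,\qquad|z-\widehat z|\le2T_j\Theta_i\,\eps\le1,\]
and $|\widehat z|\le3$. By Lemma \ref{undo} with $l=j-1$, the value of $\widehat z$ is restored between consecutive ticks of level $j$. Its final value is therefore
\[\frac G{Z_{j,a}}\,z_{\rm initial}+G\kappa_j\Big(\widehat w_a-\sum_{l\le I_j,\ a(l)=a}\mu_lv_l\Big),\]
with $\widehat w_a$ taken at the load. The bracket is at most $5/(G\kappa_j)\le\mu_i/20$ in absolute value. Using \eqref{tail} for $l>i$, and $\mu_l\in b_i\mu_i\Z$ for $l<i$, we obtain at the load
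\begin{equation}\label{read}
\operatorname{dist}\big(w_a-\mu_iv_i,\ b_i\mu_i\Z\big)\le\mu_i/10 .
\end{equation}

The loads in the two cycles are $T_j$ steps apart. In between, $w_a$ changes as follows. Writes of digits $l<i$ add multiples of $b_i\mu_i$. Each digit of level $j$ is written exactly once; digit $i$ adds $\mu_i$ modulo $b_i\mu_i$, and the later digits of level $j$ add at most $2^{-10}\mu_i$ in absolute value, by \eqref{tail}. Higher levels act at two steps at most, each time by at most $2^{-10}\mu_i$. The errors add at most $\mu_i/100$.

Let $v_i$ and $v_i'$ be the two declared values. Comparing with \eqref{read}, we see that the integer $v_i'-v_i-1$ is at distance less than $\frac12$ from $b_i\Z$.
\end{proof}

\begin{Theorem}\label{quadratic}
For every $p$, the switched system of Section \ref{local} is quadratic.
\end{Theorem}
\begin{proof}
By Proposition \ref{Q1}, only (Q2) is left. Define $\theta_k$ from the digits $d_i(k)$ above. In what follows, all constants and $o(1)$ terms are independent of the chain.

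We always have $|W^{\nu,i}|\le T_{j(i)}/P_i$, and \eqref{bill} holds on regular cycles. Hence \eqref{theta}, \eqref{irregular} and Lemma \ref{sizes} iii) give
\begin{equation}\label{paid}
\Big|\sum_{k<N}\big(W^\nu_k-s_k^\nu\theta_k\big)\Big|\le\sum_iP_i^{-1+o(1)}(1+E)\le C(1+E).
\end{equation}

Let $j=j(i)$. If two adjacent regular $j$-cycles violate the hypothesis of Lemma \ref{increment}, then, by the Cauchy--Schwarz inequality, their squared errors add up to at least $(8T_j^3\Theta_i^2)^{-1}$. There are thus at most $16\,T_j^3\Theta_i^2E$ such pairs. By Lemma \ref{sizes} iii), $\Theta_i\le P_i^{2/5+o(1)}$. Together with \eqref{irregular}, this splits $[0,N)$ into at most $P_i^{4/5+o(1)}(1+E)$ intervals on which $d_i$ is steady. The common refinement of the splittings for $d_1,\dots,d_i$ obeys a bound of the same form. Lemma \ref{arith} ii) yields
\[\sum_{k<N}\Big((\tau-\theta_k)_+-\frac{\tau^2}2\Big)\le\sum_iP_i^{-1/5+o(1)}(1+E)\le C(1+E).\]
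Since $(\tau-\theta_k)s_k^\nu\le(\tau-\theta_k)_+$, this and \eqref{paid} prove (Q2).
\end{proof}

\subsection{Discrete subsolutions}
Fix weights $\lambda_\nu>0$, and a closed cube $\CC'$ whose interior contains $\CC$ and all the $F_e(\CC)$. Put $C_0=C\sum_\nu\lambda_\nu^{-1}$, with $C>0$ as in (Q2). For $\tau\in\R^p$ let
\[S_\tau(e,x)=\sum_\nu\frac1{\lambda_\nu}\Big(\frac{\tau_\nu^2}2-\tau_\nu s^\nu(e)+W^\nu_e(x)\Big)+C_0V_e(x).\]
As in \cite{SS}, we obtain subsolutions by minimizing over paths.

\begin{Proposition}\label{subsol}
There is $C_1$ with the following property. For every $\tau\in\R^p$ there are $C_1$-Lipschitz functions $u^\pm:\CC'\to[-C_1,C_1]$ such that, for all $\xi,\xi'\in\CC'$, $x\in\CC$ and $e\in\EE$,
\begin{align}
u^+(\xi')-u^-(\xi)&\le3C_0|\xi'-\xi|^2,\label{sub1}\\
u^-(\xi')-u^+(\xi)&\le S_\tau(e,x)+3C_0\big(|x-\xi|^2+|\xi'-F_e(x)|^2\big).\label{sub2}
\end{align}
\end{Proposition}
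\begin{proof}
Replacing $\tau$ by the nearest point of $[0,1]^p$ does not increase $S_\tau$, because $s^\nu(e)\in\{0,1\}$. So we may assume $\tau\in[0,1]^p$. Let $u^-(\xi)$ be the infimum, over all chains, of
\[\sum_{k<N}S_\tau(e_k,x_k)+C_0\sum_{k<N-1}\eps_k^2+3C_0\,|\xi-F_{e_{N-1}}(x_{N-1})|^2,\]
and put $u^+(\xi')=\inf_{\xi\in\CC'}\{u^-(\xi)+3C_0|\xi'-\xi|^2\}$.

By (Q2), $u^\pm\ge-C_0$. Chains with $N=1$ give a uniform upper bound. Both functions are infima of uniformly Lipschitz functions, and \eqref{sub1} holds by definition. To get \eqref{sub2}, append $(e,x)$ to a chain and apply $|a+b+c|^2\le3(|a|^2+|b|^2+|c|^2)$ to the new error.
\end{proof}

\section{Back to the network}\label{back}

From now on $M$ is closed and connected, of dimension $n\ge10$, with $H_1(M;\R)\neq0$. We fix a Euclidean norm $|\cdot|$ on $H_1(M;\R)$. We take $p$, $h_\nu$, $\lambda_\nu$ from Lemma \ref{squares}, and the switched system from Theorem \ref{quadratic}.

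\subsection{Homology classes and lengths of the arcs}
Let $R$ be a large number. For $|c|_*=1$ put $q_\nu(c)=\lfloor R\lambda_\nu\langle c,h_\nu\rangle\rfloor$. The vectors $q(c)$ form a finite set $\mathbf Q\subset\Z^p$. For $q\in\mathbf Q$ and $e\in\EE$ define
\begin{align*}
h_{q,e}&=\sum_\nu\big(q_\nu+s^\nu(e)\big)h_\nu\in2\Gamma,\\
L_{q,e}(x)&=\frac R2+\frac1R\sum_\nu\frac1{\lambda_\nu}\Big(\frac{q_\nu^2}2+q_\nu s^\nu(e)+W_e^\nu(x)\Big)+\frac{C_0}RV_e(x).
\end{align*}
Let $|c|_*=1$, let $q\in\mathbf Q$ be arbitrary, and put $\tau_\nu=R\lambda_\nu\langle c,h_\nu\rangle-q_\nu$. Then
\[R^2=\sum_\nu\frac{(\tau_\nu+q_\nu)^2}{\lambda_\nu},\qquad R\langle c,h_{q,e}\rangle=\sum_\nu\frac{(\tau_\nu+q_\nu)(q_\nu+s^\nu(e))}{\lambda_\nu}.\]
Substituting, we find
\begin{equation}\label{identity}
L_{q,e}(x)-\langle c,h_{q,e}\rangle=S_\tau(e,x)/R .
\end{equation}
Since $q_\nu^2/2+q_\nu s^\nu\ge-\frac12$, we have $L_{q,e}\ge R/2-C/R$ on $\CC$, uniformly in $q$. We fix $R\ge2C_1$ so large that
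\begin{equation}\label{long}
L_{q,e}\ge3+\sum_\nu|h_\nu|\qquad\hbox{on }\CC.
\end{equation}

\subsection{The thickened network}
We add a horseshoe which records the symbols. Choose disjoint closed intervals $J_e\subset(0,1)$ and increasing affine bijections $\phi_e:[0,1]\to J_e$. Put
\[B=\CC'\times[-1,2]^2,\qquad B_e=\CC\times J_e\times[0,1],\]
and
\[\Phi_e(x,x^+,x^-)=\big(F_e(x),\,\phi_e^{-1}(x^+),\,\phi_e(x^-)\big).\]
The boxes $B_e$ are disjoint. The $\Phi_e:B_e\to B$ are orientation preserving embeddings with disjoint images.

Attach to the {\it slab} $B\times[0,1]$ the {\it handles} $B_e\times[1,2]$, by the inclusion at $t=1$ and by the rule $(b,2)\sim(\Phi_e(b),0)$. Here $t$ denotes the last coordinate. Let $\NN$ be the disjoint union of copies $\NN_q$, $q\in\mathbf Q$, of the resulting space. Each $\NN_q$ is an orientable $10$-dimensional thickening of a bouquet of circles. The vector field $\partial_t$ and the form $dt$ are well defined on it.

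Take a smooth $\psi\ge0$, supported in $(1,2)$, with integral $1$. Let $g^\perp$ be the Euclidean metric on the slices of the slab. On the slices of the handle $e$, let $g^\perp$ pass smoothly from the Euclidean metric, for $t$ near $1$, to its pullback by $\Phi_e$, for $t$ near $2$. For $D\ge1$ define on $\NN_q$ a smooth metric and a closed $1$-form by
\[\begin{array}{lll}
g_D=dt^2+Dg^\perp,&\omega=0&\hbox{on the slab,}\\[1mm]
g_D=\big(1+\psi(t)(L_{q,e}(x)-2)\big)^2dt^2+Dg^\perp,\quad&\omega=h_{q,e}\,\psi(t)\,dt\quad&\hbox{on the handle } e.
\end{array}\]
A flow line of $\partial_t$ crossing the slab and then the handle $e$ has length $L_{q,e}(x)$.

\begin{Proposition}\label{model}\hfill
\begin{itemize}
\item[i)] For $D$ large there is $C$ such that every curve $\gamma$ in the interior of $\NN$ satisfies $\big|\int_\gamma\omega\big|\le\len_{g_D}(\gamma)+C$.
\item[ii)] There is a compact set $\Omega$ of measure zero in the interior of $\NN$ with the following property. For each $h$ with $|h|=1$ there are flow segments $\gamma_N\subset\Omega$ of $\partial_t$, with lengths tending to infinity, such that $\int_{\gamma_N}\omega\,/\len_{g_D}(\gamma_N)\to h$.
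\end{itemize}
\end{Proposition}
\begin{proof}
i) Let $\gamma\subset\NN_q$, and choose $c$ with $|c|_*=1$ and $\langle c,\int_\gamma\omega\rangle=|\int_\gamma\omega|$. Reversing $\gamma$ and changing the sign of $c$ if necessary, we may assume $\langle c,\sum q_\nu h_\nu\rangle\ge0$. Then
\begin{equation}\label{sign}
\langle c,h_{q,e}\rangle\ge-\sum_\nu|h_\nu|\qquad\hbox{for all } e.
\end{equation}
Take $\tau$ as in \eqref{identity} and $u^\pm$ from Proposition \ref{subsol}. Put $U=u^-(x)/R$ on the face $B\times\{0\}$, and $U=1+u^+(x)/R$ on the face $B\times\{1\}$. Note that $|u^\pm|/R\le\frac12$.

By approximation we may assume that $\gamma$ is transverse to these faces. They cut it into finitely many pieces, each contained in the slab or in one handle. The integrals of $\omega$ over the first and last pieces are bounded. It thus suffices to show, for every other piece $\varsigma$, that
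\begin{equation}\label{piece}
U(\hbox{end})-U(\hbox{start})+\Big\langle c,\int_\varsigma\omega\Big\rangle\le\len_{g_D}(\varsigma).
\end{equation}
Let $\ell$ be the $g^\perp$-length of $\varsigma$. The constants below do not depend on $c$ or $D$.

If $\varsigma$ returns to the face from which it started, the left side of \eqref{piece} is at most $C\ell$. The right side is at least $\sqrt D\,\ell$.

If $\varsigma$ crosses the slab backwards, the left side is at most $0$. If it crosses the handle $e$ backwards, the left side is at most $2+\sum|h_\nu|$, by \eqref{sign}. The right side is then at least $\min_\CC L_{q,e}-1$, and \eqref{long} applies.

Suppose that $\varsigma$ crosses the handle $e$ forwards. Choose a point of $\varsigma$ at which $L_{q,e}$ is least, let $x$ be its $\CC$-coordinate, and put $L=L_{q,e}(x)-1$. By Minkowski's inequality, the right side is at least $(L^2+D\ell^2)^{1/2}$. The $\CC'$-coordinates $\xi,\xi'$ of the endpoints satisfy
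\[|x-\xi|+|\xi'-F_e(x)|\le C\min\{\ell,1\}.\]
By \eqref{sub2} and \eqref{identity}, the left side is at most $L+C\min\{\ell,1\}^2$. Since $L$ is bounded, \eqref{piece} holds for $D$ large. A forward crossing of the slab is handled in the same way, with $L=1$ and \eqref{sub1}.

ii) Let $c$ be the unit covector with $\langle c,h\rangle=1$, so that $h=\sum\lambda_\nu\langle c,h_\nu\rangle h_\nu$. For $q=q(c)$, the vector $\tau$ of \eqref{identity} lies in $[0,1]^p$. Let $(e_k,x_k)$ be the exact orbit given by (Q1). Put
\[x_k^+=\lim_{l\to\infty}\phi_{e_k}\circ\dots\circ\phi_{e_l}(0),\qquad x_0^-=\tfrac12,\qquad x^-_{k+1}=\phi_{e_k}(x_k^-).\]
The flow line in $\NN_q$ issued from $(x_0,x_0^+,x_0^-,0)$ crosses the handles $e_0,e_1,\dots$ in turn. The average of $h_{q,e_k}$ tends to $\sum(q_\nu+\tau_\nu)h_\nu=Rh$, and that of $S_\tau(e_k,x_k)$ tends to $0$. By \eqref{identity}, the average of $L_{q,e_k}(x_k)$ tends to $R$. This gives the required limit.

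Let $\Omega$ be the closure of the union of these half-lines. It lies in the interior of $\NN$. It has measure zero because $x^+$ stays in a Cantor set of measure zero.
\end{proof}

We fix $D$ as in Proposition \ref{model}.

\subsection{Embedding the network in $M$}
Let $\NN'$ be a compact domain with smooth boundary in the interior of $\NN$, containing $\Omega$ in its interior. Fix a metric $g_0$ on $M$.

Choose disjoint embedded bouquets in $M$, one for each $q$, whose loops represent the classes $h_{q,e}$. This is possible by general position. Since $h_{q,e}\in2\Gamma$, the loops can be taken homotopic to squares, so that they preserve orientation. A regular neighbourhood of the $q$-th bouquet is an $n$-ball with orientably attached $1$-handles. So is the product of $\NN_q$ with an $(n-10)$-ball. By the disc theorem the two are diffeomorphic, with corresponding handles, after rounding corners \cite[Chapter VI]{Kosinski}. We obtain an embedding $\iota:\NN'\to M$ such that $\iota^*\omega_M-\omega$ is exact.

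Given any embedding with this property, we regard $\NN'$ as a subset of $M$. We say that a metric $g_1$ on $M$ is {\it adapted} to the embedding if:
\begin{itemize}
\item[-] $|\partial_t|_{g_1}=|\partial_t|_{g_D}$ on $\Omega$;
\item[-] $g_1\ge\pi^*g_D$ on some neighbourhood $O$ of $\Omega$ in $M$, where $\pi:O\to\NN'$ is the nearest point projection for $g_0$.
\end{itemize}
Adapted metrics exist. It suffices to add to $\pi^*g_D$ a metric on the fibres of $\pi$, declaring them orthogonal to $\NN'$, and to extend the result to $M$.

\begin{Proposition}\label{extend}
Let $g_1$ be adapted. There is a smooth $f\geq 1$ such that every metric $g\ge f^2g_1$ which agrees with $g_1$ on $\Omega$ has stable norm $|\cdot|$. Moreover $f=1$ on $\Omega$.
\end{Proposition}
\begin{proof}
By Proposition \ref{model} ii) and \eqref{closing}, $\|h\|_g\le|h|$ for all $h$.

For the converse, take open sets $\Omega\subset O_1\Subset O_2\Subset O$. Take $f\geq1$ equal to $1$ on $\Omega$ and to a large constant $\Lambda$ outside $O_1$. The form $\omega_M-\pi^*\omega$ has a bounded primitive on $\overline{O_2}$. By Proposition \ref{model} i), there is $C_2$, independent of $\Lambda$, with
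\[|[\gamma]|\le\len_g(\gamma)+C_2\qquad\hbox{for all }\gamma\subset\overline{O_2}.\]
For $\Lambda$ large, curves avoiding $O_1$ satisfy $|[\gamma]|\le\frac12\len_g(\gamma)$. Those among them which meet both $\partial O_1$ and $\partial O_2$ have length at least $2C_2$, so that $|[\gamma]|\le\len_g(\gamma)-C_2$.

A closed curve either lies in $\overline{O_2}$, or avoids $O_1$, or splits into arcs which alternately lie in $\overline{O_2}$ and are of the kind last described. In every case $|[\gamma]|\le\len_g(\gamma)+C_2$. Hence $k|h|\le\ell_g(kh)+C_2$ for $h\in\Gamma$, and $|h|\le\|h\|_g$.
\end{proof}

To control the conformal class we use Gromov's form of the Nash theorem \cite[\S3.1.7]{Gromov}. It states that a strictly short embedding of a closed $C^\infty$ Riemannian $m$-manifold into a Riemannian manifold of dimension at least $(m+2)(m+3)/2$ can be uniformly approximated by $C^\infty$ isometric embeddings.

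\begin{Proposition}\label{conformal}
If $n\ge78$, the embedding can be chosen so that some metric conformal to $g_0$ is adapted.
\end{Proposition}
\begin{proof}
Extend $g_{2D}$ and the map $\iota$ to the double of $\NN'$, and perturb the extension of $\iota$ to an embedding. It is strictly short for $\Lambda g_{2D}$ if $\Lambda$ is large. The theorem above, with $m=10$, gives an embedding homotopic to $\iota$ for which $g_0|_{\NN'}=\Lambda g_{2D}$.

Let $\vartheta$ be the largest eigenvalue of $\pi^*g_D$ with respect to $g_0$. At points of $\Omega$, the eigenvalues are $1/\Lambda$ in the direction $\partial_t$, then $1/(2\Lambda)$ along the slices, and $0$ in the normal directions. So $\vartheta$ is simple, hence smooth, near $\Omega$. Any metric conformal to $g_0$ and equal to $\vartheta g_0$ near $\Omega$ is adapted.
\end{proof}

\section{Summary of the Main Results}\label{summary}

\noindent{\bf Main Theorem.} {\it Let $M$ be a closed connected manifold of dimension $n\ge10$, and let $|\cdot|$ be any Euclidean norm on $H_1(M;\R)\ne0$.

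\begin{itemize}
\item[I.] {\sc General manifolds.} There is a $C^\infty$ Riemannian metric $g$ on $M$ with the following properties.
\begin{itemize}
\item[(i)] {\sc (Stable norm)} $\|\cdot\|_g=|\cdot|$. Equivalently, the critical value of \eqref{eik} is $|c|_*$ for every $c$.
\item[(ii)] {\sc (Flexibility)} There is a compact set $\Omega$ of measure zero such that every metric $g'\ge g$ which agrees with $g$ on $\Omega$ has the same stable norm.
\item[(iii)] {\sc (No classical solutions)} If the class of $c$ is nonzero, then \eqref{eik} has no $C^1$ solution.
\item[(iv)] {\sc (Conformal class)} If $n\ge78$, then $g$ can be chosen in any given conformal class.
\end{itemize}
\item[II.] {\sc Tori.}
\begin{itemize}
\item[(i)] {\sc (Non-rigidity)} For $n\geq10$, every flat metric on $\T^n$ has the same stable norm as some non-flat $C^\infty$ metric.
\item[(ii)] {\sc (Non-integrability)} For $n\ge10$, there is a $C^\infty$ Tonelli Lagrangian on $\T^n$ with $\alpha(c)=\frac12|c|^2$ and $\beta(h)=\frac12|h|^2$, whose only invariant Lipschitz Lagrangian graph is the zero section.
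\item[(iii)] {\sc (Round effective fronts)} For $n\ge78$, there is a non-constant $v\in C^\infty(\T^n)$, $v>0$, such that $u_t+v(x/\eps)|Du|=0$ homogenizes to $u_t+|Du|=0$.
\end{itemize}
\end{itemize}}

\begin{proof}
I. Propositions \ref{extend} and \ref{conformal} give a metric satisfying (i), (ii) and (iv). Choose a closed coordinate ball disjoint from $\Omega$. Multiply the metric by a function $\ge1$, equal to $1$ outside the open ball, so that the distance from the centre to the boundary sphere exceeds the intrinsic diameter of that sphere. Properties (i), (ii), (iv) are preserved. In the universal cover, no complete minimizing geodesic now passes through a lift of the centre, since it could be shortened along the sphere.

Suppose that $u$ is a $C^1$ solution of \eqref{eik} and that $c$ is not exact. Then $a>0$. By Peano's theorem, the continuous unit vector field dual to $(c+du)/a$ has a complete integral curve through every point. The lifts of these curves are calibrated by a primitive of $(c+du)/a$, hence minimizing. This is a contradiction, and (iii) follows.

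II. On a flat torus, \eqref{eik} has a smooth solution for every $c$. So the metrics of part I are not flat, which proves (i). For (ii) take the Lagrangian $\frac12|\dot x|_g^2$. The Hamiltonian is constant on an invariant Lipschitz Lagrangian graph, so such a graph comes from a $C^1$ solution of \eqref{eik}. By I(iii) its class is zero, and then $a=0$. For (iii) use I(iv) to write $g=v^{-2}|dx|^2$. The effective Hamiltonian is the critical value of \eqref{eik}, by \cite{LPV}, and $v$ is not constant because $g$ is not flat.
\end{proof}

\appendix
\section{}\label{proofs}

\begin{proof}[Proof of Lemma \ref{sizes}]
Item i) and the inequality $T_j\le K_j^2$ follow from the identity $\delta_{m+1}=\delta_m^{\,m+1+m_*}$. The same identity gives $K_j^2\le\delta_{m_{j-1}+3}^{-1/2}$, which is the bound used for $Q^\nu_j$ and $A^\nu_j$ in the smooth realization.

By Chebyshev's estimate, $b_i=O(i^2)$. Hence $I_j$, $\sum_{i\le I_j}b_i$ and the numbers $\log\mu_i^{-1}$, $i\le I_j$, are at most $2^{Cj^2}$ for an absolute constant $C$. On the other hand, $\log_2K_j\ge(j+m_*)!/2$. For $m_*$ large we also have $\log\kappa_j^{-1}\le(\log_2K_j)^2$. This proves ii).

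For iii), note that $P_i\ge i!$, whereas
\[\log T_j\le\log\kappa_j^{-1}=2^{O(j\log j)}=o(I_{j-1})=o(i).\]
Since the $b_l$ increase, the product of those with $l\le i$ and $a(l)=a(i)$ lies between $P_i^{1/5}$ and $b_iP_i^{1/5}$. The remaining factor of $\mu_i^{-1}$ is at most $2^{(j+10)i}$. This is $P_i^{o(1)}$, because $j=O(\sqrt{\log i})$. It follows that $\mu_i^{-1}=P_i^{1/5+o(1)}$, and also that $Z_{j-1}\le P_i^{1/5+o(1)}$. Finally,
\[\sum_{l\le j-2}\log Z_l=O(j^2I_{j-2})=o(i).\qedhere\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{arith}]
Suppose that $d_1,\dots,d_i$ are steady on an interval $J$, and put $T=T_{j(i)}$. Split $J$ into at most $T$ progressions $k=k_0+Tt$. Along each of them, and for each $l\le i$, the digit $d_l$ is an affine function of $t$ modulo $b_l$, with invertible slope $T/T_{j(l)}$. By the Chinese remainder theorem, the values of $(d_1,\dots,d_l)$ correspond bijectively to the residues of $t$ modulo $P_l$. This proves i).

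Let $\theta^{(i)}$ be the last expression in \eqref{theta}, truncated after $i$ terms. It is the midpoint of the interval of length $1/P_i$ determined by $d_1,\dots,d_i$. Put
\[\Delta_i=(\tau-\theta^{(i)})_+-(\tau-\theta^{(i-1)})_+,\]
so that $|\Delta_i|\le b_i/P_i$. Let $\overline\Delta_i$ be the mean of $\Delta_i$ over all values of the digits. Convergence of Riemann sums gives
\[(\tau-\theta)_+-\frac{\tau^2}2=\sum_{i\geq1}(\Delta_i-\overline\Delta_i).\]
It is thus enough to bound the sum of $\Delta_i-\overline\Delta_i$ along one of the progressions by $2ib_i^3/P_i$.

Let $d_1^*,d_2^*,\dots$ be digits of $\tau$, and consider at most $P_i$ consecutive values of $t$. Group them according to the first $l<i$ with $d_l\ne d_l^*$, and to the value of $d_l$. Put the $t$ for which there is no such $l$ in one further group. There are at most $ib_i$ groups.

If $d_l>d_l^*$, then $\Delta_i=0$. If $d_l<d_l^*$, then $\Delta_i=-(d_i-\frac{b_i-1}2)/P_i$. In this case the group is a progression of difference $P_l$, along which $d_i$ runs cyclically through all residues; so any $b_i$ consecutive terms add up to zero. The further group has at most $b_i$ elements. Each group therefore contributes at most $b_i^2/P_i$, and $|\sum_t\Delta_i|\le ib_i^3/P_i$.

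Applied to a full period, this gives $P_i|\overline\Delta_i|\le ib_i^3/P_i$. Since the sum of $\Delta_i-\overline\Delta_i$ over each full period vanishes, the required bound follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AK} D.~V. Anosov and A.~B. Katok, {\it New examples in smooth ergodic theory. Ergodic diffeomorphisms}, Trans. Moscow Math. Soc. 23 (1970), 1--35.

\bibitem{BB} I. Babenko and F. Balacheff, {\it Sur la forme de la boule unit\'e de la norme stable unidimensionnelle}, Manuscripta Math. 119 (2006), 347--358.

\bibitem{Bangert94} V. Bangert, {\it Geodesic rays, Busemann functions and monotone twist maps}, Calc. Var. Partial Differential Equations 2 (1994), 49--63.

\bibitem{BangertICM} V. Bangert, {\it Minimal foliations and laminations}, Proceedings of the ICM (Z\"urich, 1994), Birkh\"auser, 1995, 453--464.

\bibitem{Bennett} C.~H. Bennett, {\it Logical reversibility of computation}, IBM J. Res. Develop. 17 (1973), 525--532.

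\bibitem{BI94} D. Burago and S. Ivanov, {\it Riemannian tori without conjugate points are flat}, Geom. Funct. Anal. 4 (1994), 259--269.

\bibitem{BI95} D. Burago and S. Ivanov, {\it On asymptotic volume of tori}, Geom. Funct. Anal. 5 (1995), 800--808.

\bibitem{BIK} D. Burago, S. Ivanov and B. Kleiner, {\it On the structure of the stable norm of periodic metrics}, Math. Res. Lett. 4 (1997), 791--808.

\bibitem{CIPP} G. Contreras, R. Iturriaga, G.~P. Paternain and M. Paternain, {\it Lagrangian graphs, minimizing measures and Ma\~n\'e's critical values}, Geom. Funct. Anal. 8 (1998), 788--809.

\bibitem{Gromov} M. Gromov, {\it Partial Differential Relations}, Springer, 1986.

\bibitem{GromovMS} M. Gromov, {\it Metric Structures for Riemannian and Non-Riemannian Spaces}, Birkh\"auser, 1999.

\bibitem{Halton} J.~H. Halton, {\it On the efficiency of certain quasi-random sequences of points in evaluating multi-dimensional integrals}, Numer. Math. 2 (1960), 84--90.

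\bibitem{Hedlund} G.~A. Hedlund, {\it Geodesics on a two-dimensional Riemannian manifold with periodic coefficients}, Ann. of Math. 33 (1932), 719--739.

\bibitem{Hooper} P.~K. Hooper, {\it The undecidability of the Turing machine immortality problem}, J. Symbolic Logic 31 (1966), 219--234.

\bibitem{JTY} W. Jing, H.~V. Tran and Y. Yu, {\it Effective fronts of polytope shapes}, Minimax Theory Appl. 5 (2020), 347--360.

\bibitem{Kosinski} A.~A. Kosinski, {\it Differential Manifolds}, Academic Press, 1993.

\bibitem{LPV} P.-L. Lions, G. Papanicolaou and S.~R.~S. Varadhan, {\it Homogenization of Hamilton--Jacobi equations}, unpublished manuscript, 1987.

\bibitem{MNS} F.~C. Marques, A. Neves and A. Sun, {\it Rigidity and non-rigidity of the stable norm on $T^n$}, preprint.

\bibitem{MS} D. Massart and A. Sorrentino, {\it Differentiability of Mather's average action and integrability on closed surfaces}, Nonlinearity 24 (2011), 1777--1793.

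\bibitem{Mather90} J.~N. Mather, {\it Differentiability of the minimal average action as a function of the rotation number}, Bol. Soc. Brasil. Mat. 21 (1990), 59--70.

\bibitem{Mather04} J.~N. Mather, {\it Examples of Aubry sets}, Ergodic Theory Dynam. Systems 24 (2004), 1667--1723.

\bibitem{Moore} C. Moore, {\it Generalized shifts: unpredictability and undecidability in dynamical systems}, Nonlinearity 4 (1991), 199--230.

\bibitem{PSS} M. Pozza, A. Siconolfi and A. Sorrentino, {\it Homogenization of Hamilton--Jacobi equations on networks}, arXiv:2411.03803.

\bibitem{Schuchman} L. Schuchman, {\it Dither signals and their effect on quantization noise}, IEEE Trans. Commun. Technol. 12 (1964), 162--165.

\bibitem{SS} A. Siconolfi and A. Sorrentino, {\it Global results for Eikonal Hamilton--Jacobi equations on networks}, Anal. PDE 11 (2018), 171--211.

\bibitem{Whitney} H. Whitney, {\it A function not constant on a connected set of critical points}, Duke Math. J. 1 (1935), 514--517.

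\end{thebibliography}

\end{document}
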